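# One Gaussian state for all Gaussian channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** To every finite-energy bosonic state we assign a Gaussian state with the same entropy and no larger covariance matrix. Replacing independent inputs by their assigned states does not increase the output entropy of any Gaussian channel. It follows that Gaussian states give the sharp constants in entropic Brascamp–Lieb inequalities with any number of independent inputs and outputs, arbitrary Gaussian noise, and any family of quadratic energy bounds. A companion theorem shows that the classical capacity of a Gaussian channel is additive with that of every finite-dimensional channel. We also obtain a multiport entropy photon-number inequality and the sharp entropic uncertainty relation for $N$ equally spaced quadratures.

## 1. Introduction

Weis and Shirokov [1] showed that the minimal output entropy of a channel under one or two energy constraints can be computed on pure states. Their reduction fails in general for three constraints. For the bosonic channels that motivate such constraints, the underlying question is which states are actually optimal. The Gaussian optimizer conjectures [2, 3] predict that Gaussian states are.

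### Best previous results

- **Phase-insensitive channels.** Giovannetti, Holevo and García-Patrón [4] found the unconstrained minimal output entropy. De Palma, Trevisan and Giovannetti [5] treated one mode at fixed input entropy.
- **Two inputs, one output.** OpenAI [6] proved the entropy photon-number inequality for the beam splitter.
- **One input, one output.** Gao and Adesso [7], following [8, 9], determined the classical capacity of all multimode Gaussian channels and the entanglement of formation of all Gaussian states. They proved additivity within the Gaussian class. Their key step is a relative entropy inequality for a single Gaussian channel.
- **Several outputs.** Sharp quantum Brascamp–Lieb inequalities were known for geometric data [10] and in the scale-invariant case, where the constant is the classical one [11]. The classical theory goes back to Lieb [12]; see [13] for independent inputs.
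- **Arbitrary partner channels.** Additivity with every partner fails in general [14]. It was known for special classes, such as entanglement-breaking channels and their complements; see [15].

Related recent work on Gaussian optimizers, Rényi entropies, Young's inequality and entropy contraction is in [16–19].

### Conventions

Logarithms are natural. An $n$-mode system has quadratures $R_1,\dots,R_{2n}$ with $[R_a,R_b]=i\Omega_{ab}$. It may be accompanied by a finite-dimensional system $M$. **All states have finite energy**, meaning $\sum_a\operatorname{Tr}\rho R_a^2<\infty$.

The covariance matrix of $\rho$ is $V(\rho)$, normalized so that the vacuum has $I/2$. A real symmetric $V$ is a covariance matrix if $V^\pm:=V\pm\frac i2\Omega\ge0$. We call it *strict* if $V^\pm>0$. The centered Gaussian state with covariance $V$ is $\gamma_V$, and $s(V)=S(\gamma_V)$ is its entropy.

The characteristic function $\chi_X(\xi)$ is the trace of $Xe^{i\xi\cdot R}$ over the bosonic factor. It determines the trace-class operator $X$. Up to an irrelevant displacement, a Gaussian channel $\Phi=(B,Y)$ is given by
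$$\chi_{\Phi(X)}(\xi)=e^{-\xi^TY\xi/2}\chi_X(B^T\xi),\qquad Y\pm\tfrac i2(\Omega'-B\Omega B^T)\ge0. \tag{1}$$
We call $\Phi$ *noisy* if the last matrix is positive definite.

### New results

**Theorem A (Gaussian rearrangement).** There is a map $\rho\mapsto\rho^\flat$ from bosonic states to centered Gaussian states on the same modes such that
$$S(\rho^\flat)=S(\rho),\qquad V(\rho^\flat)\le V(\rho),$$
and
$$S\big(\Phi(\rho_1^\flat\otimes\dots\otimes\rho_m^\flat)\big)\le S\big(\Phi(\rho_1\otimes\dots\otimes\rho_m)\big) \tag{2}$$
for every $m$, all states $\rho_1,\dots,\rho_m$ and every Gaussian channel $\Phi$.

The state $\rho^\flat$ depends neither on the channel nor on the other inputs.

**Theorem B (splitting off an arbitrary system).** Let $A$ be bosonic and $M$ finite-dimensional. Let $\pi$ be a Borel probability measure on the states of $A^{\otimes N}\otimes M$ whose barycenter $\bar\rho$ has finite energy. Let $\bar V$ be the average of the $N$ diagonal blocks of $V(\bar\rho)$.

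There exist a covariance matrix $V\le\bar V$ and a probability measure $\nu$ on the states of $M$, with barycenter $\bar\rho_M$, such that
$$N\,S(\Phi(\gamma_V))+\int S(\Psi(\mu))\,d\nu(\mu)\le\int S\big((\Phi^{\otimes N}\otimes\Psi)(\rho)\big)\,d\pi(\rho) \tag{3}$$
for every Gaussian channel $\Phi$ on $A$ and every finite-dimensional channel $\Psi$ on $M$. Equality holds when both channels are identities.

Both theorems rest on a variational statement. For $i=1,\dots,m$, let $A_i$ be bosonic and $M_i$ finite-dimensional. For $k$ in a finite set, let $\Lambda_k=\Phi_k\otimes\Psi_k$. Here $\Phi_k=(B_k,Y_k)$ is a Gaussian channel on $A_1\cdots A_m$, with blocks $B_k=(B_{k1},\dots,B_{km})$, and $\Psi_k$ is any finite-dimensional channel on $M_1\cdots M_m$.

Fix numbers $c_k,\lambda_i>0$, real positive definite matrices $H_i$, and Hermitian operators $J_i$ on $M_i$. For states $\rho_i$ on $A_iM_i$, put
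$$F(\rho_1,\dots,\rho_m)=\sum_kc_kS\Big(\Lambda_k\big(\textstyle\bigotimes_i\rho_i\big)\Big)+\displaystyle\sum_i\Big[-\lambda_iS(\rho_i)+\tfrac12\operatorname{tr}H_iV(\rho_i)+\operatorname{Tr}J_i\rho_i\Big].$$
For strict $V$, define the real positive definite matrix
$$G(V)=\int_{-1/2}^{1/2}(V+it\Omega)^{-1}dt .$$

**Theorem C (only Gaussian minimizers).** Suppose the $\Phi_k$ are noisy. Then the equations
$$H_i=\lambda_iG(V_i)-\sum_kc_kB_{ki}^TG(V_k')B_{ki},\qquad V_k'=\sum_iB_{ki}V_iB_{ki}^T+Y_k \tag{4}$$
have exactly one solution in strict covariance matrices $V_i$. The functional $F$ attains its minimum. Up to displacements, every minimizer has the form $\rho_i=\gamma_{V_i}\otimes\mu_i$.

With one input, one output and no $M_i$, Theorem C is essentially the inequality of [7]. To my knowledge, the general case and Theorems A and B are new. Section 6 derives their consequences.

### Method and credit

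The plan of combining a second variation at a minimizer with an interpolation lemma is due to [6]. It was extended to non-thermal reference states in [7]. Comparing an unknown extremizer with a Gaussian one goes back to [12].

We add three ingredients. Displacements are shown directly to be null vectors of the Hessian, so no Euler–Lagrange equation or higher moments are needed. A vector-valued Stein defect handles all inputs, outputs and auxiliary systems together. Finally, uniqueness and convex duality make the Gaussian competitor independent of the channel.

The map $\flat$ is obtained by compactness and is not claimed to be unique. Negative weights $c_k$, as in the coherent information, are not covered.

### Standard facts

We use the following; see [2, 20, 21].

**(F1)** The states of energy at most $E$ form a trace-norm compact set. On it, $S$ is continuous and is $O(\log E)$ as $E\to\infty$. In particular, output entropies of the noisy channels $(B,Y+\varepsilon I)$ converge to those of $(B,Y)$ as $\varepsilon\downarrow0$.

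**(F2)** The relative entropy $D(X\|Z)=\operatorname{Tr}(X\log X-X\log Z+Z-X)$ decreases under channels. For finite-rank projections $\Pi\uparrow I$, we have $D(\Pi X\Pi\|\Pi Z\Pi)\uparrow D(X\|Z)$.

**(F3)** A bosonic state satisfies $S(\rho)\le s(V(\rho))$. The Williamson normal form gives
$$s(V)=n+\tfrac12\int_{-1/2}^{1/2}\log\det(V+it\Omega)\,dt .$$
The function $s$ is continuous, increasing and concave. At strict $V$ it is smooth, with gradient $\frac12G(V)$.

## 2. An interpolation lemma

Let $L$ be the logarithmic mean:
$$L(p,q)=\frac{p-q}{\log p-\log q}=\Big(\int_0^1\frac{dt}{tp+(1-t)q}\Big)^{-1}.$$
The next lemma is the four-weight interpolation theorem of [6]. We include a proof, in which a fixed-point iteration replaces the conformal mapping argument used there.

**Lemma 1.** Let $E$ be a finite complex matrix. Attach positive numbers $p,q,u,v$ to each row index and each column index. Call a positive function $w$ of these numbers *admissible* if
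$$\sum_\beta\frac{|(Ex)_\beta|^2}{w_\beta}\le\sum_\alpha\frac{|x_\alpha|^2}{w_\alpha}\quad\text{for all }x.$$
If $pL(u,v)$, $qL(u,v)$, $uL(p,q)$ and $vL(p,q)$ are admissible, then so is $L(pu,qv)$.

*Proof.* By duality, admissibility means $\sum w_\alpha|(E^*x)_\alpha|^2\le\sum w_\beta|x_\beta|^2$. It is therefore preserved by positive linear combinations and positive pointwise limits.

If $w_1,w_2,w_3$ are admissible, so is
$$w=\min_{t\in\mathbb R}\big[w_1t^2+w_2(1-t)^2+w_3(t-\tfrac12)^2\big]. \tag{5}$$
Indeed, in each coordinate $w|x|^2$ is the minimum over $x'\in\mathbb C$ of $w_1|x'|^2+w_2|x-x'|^2+w_3|x'-x/2|^2$. Choose the minimizing vector $x'$ and apply the three inequalities to $x'$, $x-x'$ and $x'-x/2$. Omitting $w_3$ shows that $(w_1^{-1}+w_2^{-1})^{-1}$ is admissible. Hence arithmetic and harmonic integrals preserve admissibility.

Call $f$ *good* if $L(p,q)L(u,v)f$ is admissible. By hypothesis,
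$$(a,b)=\frac{(p,q)}{L(p,q)},\qquad(a',b')=\frac{(u,v)}{L(u,v)}$$
are good. Since $L(a,b)=L(a',b')=1$, we must show that
$$\phi=L(aa',bb')=\frac{aa'-bb'}{a-b+a'-b'}$$
is good. The function $1=L(a,b)$ is good. So are $z=ab=\int_0^1(t/a+(1-t)/b)^{-1}dt$ and $z'=a'b'$.

Write $a,b=re^{\pm r}/\sinh r$. Then $z=(r/\sinh r)^2\in(0,1]$, and $(a+b)/2=r\coth r=:\vartheta(z)$. Expanding in $r^2$ shows that $\vartheta$ is smooth up to $z=1$, with $\vartheta(1)=1$ and $\vartheta'(1)=-1$. Put
$$g=-\vartheta',\qquad y(z)=\frac{\vartheta(z)-1}{1-z}>0.$$
From $dz/dr=2z(1-\vartheta)/r$ and $d\vartheta/dr=(\vartheta-z)/r$ we get
$$g(z)=\frac1{2z}\Big(1+\frac1{y(z)}\Big),\qquad y(z)=\int_0^1g(1-t+tz)\,dt. \tag{6}$$

A Stieltjes function has the form $c+\int_{[0,\infty)}(z+t)^{-1}d\sigma(t)$ with $c\ge0$ and $\sigma\ge0$. These functions form a convex cone closed under pointwise limits. The cone is also closed under $f\mapsto f(1-t+tz)$ for $t\in[0,1]$, and under $f\mapsto1/(zf)$ for $f\ne0$ [22, Chapters 2 and 7]. Iterating (6) from $y_0=1$ therefore produces Stieltjes functions $g_n,y_n$.

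On $(0,1]$ we have $y,y_n\ge\frac12$. In that range the map $\log y\mapsto\log(1+1/y)$ is $\frac23$-Lipschitz. So for each $z_0>0$, the quantity $\sup_{[z_0,1]}|\log(y_n/y)|$ contracts by a factor $\frac23$ at each step. Hence $g_n\to g$ locally uniformly on $(0,1]$.

If $\zeta$ is good, then $1/g_n(\zeta)$ is a harmonic combination of $1$ and the functions $\zeta+t$, so it is good. Consequently
$$\eta=\Big(2\int_0^1g(tz+(1-t)z')\,dt\Big)^{-1}$$
is good. Its definition gives $z+2\eta\vartheta(z)=z'+2\eta\vartheta(z')$, that is,
$$(a+\eta)(b+\eta)=(a'+\eta)(b'+\eta).$$
Thus $b+\eta=c(a'+\eta)$ and $b'+\eta=c(a+\eta)$ for some $c>0$. Substitution, and continuity when $c=1$, yield
$$\phi+\eta=\frac{(a+\eta)(a'+\eta)}{a+a'+2\eta}+\frac{(b+\eta)(b'+\eta)}{b+b'+2\eta}.$$
Since $t^2+(1-t)^2-\frac12=2(t-\frac12)^2$, this says that $\phi$ is the sum of the expressions (5) for $(a,a',2\eta)$ and $(b,b',2\eta)$. So $\phi$ is good. ∎

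## 3. Second variations and the Stein defect

Let $\tau=\sum_jp_j|j\rangle\langle j|$ be a state, where only nonzero eigenvalues are listed. For an operator $X$ on the support of $\tau$, put
$$\|X\|_\tau^2=\sum_{j,l}\frac{|X_{jl}|^2}{L(p_j,p_l)},\qquad\|X\|_{\tau,<}^2=\sum_{j,l}\frac{|X_{jl}|^2}{p_j},\qquad\|X\|_{\tau,>}^2=\sum_{j,l}\frac{|X_{jl}|^2}{p_l}.$$
The first is the Bogoliubov–Kubo–Mori norm, with inner product $\langle\cdot,\cdot\rangle_\tau$. From now on, $\Pi$ denotes a projection onto finitely many of the $|j\rangle$.

Call $X$ *$\tau$-bounded* if it is a linear combination of operators lying between $0$ and $\tau$. Then $X=\tau^{1/2}Z\tau^{1/2}$ with $Z$ bounded, so all three norms are finite. Finite matrices in the basis $|j\rangle$ are $\tau$-bounded. A channel $\Lambda$ maps $\tau$-bounded operators to $\Lambda(\tau)$-bounded ones.

**Lemma 2.** Let $X$ be $\tau$-bounded.

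(a) For every channel $\Lambda$ and $\bullet\in\{<,>\}$, we have $\|\Lambda X\|_{\Lambda\tau,\bullet}\le\|X\|_{\tau,\bullet}$.

(b) If $X$ is Hermitian and traceless, then
$$2S(\tau)-S(\tau+tX)-S(\tau-tX)=t^2\|X\|_\tau^2+o(t^2).$$

*Proof.* (a) The number $\|X\|^2_{\tau,<}$ is the best constant $C$ in $|\operatorname{Tr}Z^*X|^2\le C\operatorname{Tr}\tau ZZ^*$, over bounded $Z$. Apply this to $\Lambda^*(Z)$ and use the Schwarz inequality $\Lambda^*(Z)\Lambda^*(Z)^*\le\Lambda^*(ZZ^*)$. Taking adjoints gives the other case.

(b) The left side equals $\sum_\pm D(\tau\pm tX\|\tau)$. In finite dimensions, Taylor's formula gives
$$D(\tau+tX\|\tau)=t^2\int_0^1(1-r)\|X\|^2_{\tau+rtX}\,dr. \tag{7}$$
Moreover $\|X\|_\omega^2=\int_0^\infty\operatorname{Tr}[X(\omega+u)^{-1}]^2du$ is decreasing in $\omega$ and homogeneous of degree $-1$. If $\pm X\le C\tau$ and $C|t|<1$, then (7) lies between the two numbers $\frac12t^2\|X\|_\tau^2/(1\pm C|t|)$. By (F2), these bounds pass from the compressions by $\Pi$ to infinite dimensions. ∎

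Put $K=\Omega^{-1}R$. The displacement of $\tau$ by $x\in\mathbb R^{2n}$ is $\tau_x=e^{ix\cdot K}\tau e^{-ix\cdot K}$. Finite energy makes
$$d_a=i[K_a,\tau],\qquad e_a=\tfrac12(R_a\tau+\tau R_a)$$
trace class. The Weyl relations give
$$\chi_{d_a}=i\xi_a\chi_\tau,\qquad\chi_{e_a}=-i\partial_a\chi_\tau. \tag{8}$$
Call $\tau$ *regular* if its support is invariant under all displacements. Then $R_a|j\rangle$ lies in the support, so $d_a$ and $e_a$ are operators on the support.

**Lemma 3.** Fix $x$, and let $\bar\tau_\theta=\frac12(\tau_{\theta x}+\tau_{-\theta x})$.

(a) If $\tau$ is regular, then
$$\liminf_{\theta\to0}\theta^{-2}[S(\bar\tau_\theta)-S(\tau)]\ge\tfrac12\|x\cdot d\|_\tau^2 .$$

(b) Suppose $\tau=\int\omega_\zeta\,\varphi(\zeta)\,d\zeta$, where $\omega$ is a state and $\varphi$ is the centered normal density with covariance $\varepsilon I$. Then $D(\tau_x\|\tau)\le|x|^2/(2\varepsilon)$, the state $\tau$ is regular, and
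$$\lim_{\theta\to0}\theta^{-2}[S(\bar\tau_\theta)-S(\tau)]=\tfrac12\|x\cdot d\|_\tau^2<\infty.$$

*Proof.* (a) We have $S(\bar\tau_\theta)-S(\tau)=\frac12\sum_\pm D(\tau_{\pm\theta x}\|\bar\tau_\theta)$. Compress by $\Pi$. By (F2) and (7), each relative entropy is at least $\frac12\theta^2\|\Pi(x\cdot d)\Pi\|_\tau^2+o(\theta^2)$. Now let $\Pi$ increase.

(b) Apply data processing to the channel $f\mapsto\int\omega_\zeta f(\zeta)\,d\zeta$ and two shifted normal densities. This gives the bound on $D(\tau_x\|\tau)$, which implies regularity. With $\ell_j=-\log p_j$,
$$S(\bar\tau_\theta)-S(\tau)\le\sum_j\ell_j\langle j|\bar\tau_\theta-\tau|j\rangle=\tfrac12\sum_\pm D(\tau_{\pm\theta x}\|\tau)<\infty. \tag{9}$$

The mixing density of $\bar\tau_\theta$ is $\varphi(\zeta)e^{-\theta^2|x|^2/(2\varepsilon)}\cosh(\theta x\cdot\zeta/\varepsilon)$. For $|\theta|\le1$, it differs from $\varphi$ by at most a constant times $\theta^2\varphi(\zeta)\cosh(x\cdot\zeta/\varepsilon)$. Therefore
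$$|\langle j|\bar\tau_\theta-\tau|j\rangle|\le C\theta^2\langle j|\bar\tau_1|j\rangle,$$
and $\sum_j\ell_j\langle j|\bar\tau_1|j\rangle<\infty$ by (9).

Since $(\tau-p_j)|j\rangle=0$, the number $\langle j|\tau_{\theta x}-\tau|j\rangle$ is the expectation of $\tau-p_j$ in the vector $(e^{-i\theta x\cdot K}-1)|j\rangle$. Thus
$$\theta^{-2}\langle j|\bar\tau_\theta-\tau|j\rangle\to q_j:=\sum_l(p_l-p_j)|(x\cdot K)_{jl}|^2.$$
By dominated convergence, the middle term of (9) divided by $\theta^2$ tends to the absolutely convergent sum $\sum_j\ell_jq_j$.

To evaluate this sum, put $\ell_j^T=\min(\ell_j,T)$. Finite energy justifies the symmetrization
$$\sum_j\ell_j^Tq_j=\tfrac12\sum_{j,l}(\ell_j^T-\ell_l^T)(p_l-p_j)|(x\cdot K)_{jl}|^2.$$
As $T\to\infty$, the right side increases to $\frac12\|x\cdot d\|^2_\tau$. This gives the upper bound, and (a) gives the lower bound. ∎

Now let $\tau$ be centered and regular, with all $\|d_a\|_\tau$ finite. Then all $\|e_a\|_\tau$ are finite, because
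$$\frac{(p+q)^2}{L(p,q)}\le\frac{(p-q)^2}{L(p,q)}+2(p+q).$$
The mean functionals $\mathsf r_b(X)=\sum_{j,l}X_{jl}(R_b)_{lj}$ are bounded for $\|\cdot\|_\tau$, by finite energy and $L(p,q)\le(p+q)/2$. They satisfy
$$\mathsf r_b(d_a)=\delta_{ab},\qquad\mathsf r_b(e_a)=V(\tau)_{ab}. \tag{10}$$

For strict $V$, define the *Stein defect* to be the $2n$-tuple of traceless Hermitian operators
$$\Delta=Vd-e,\qquad\text{so that}\qquad\chi_\Delta=i(V\xi+\nabla)\chi_\tau. \tag{11}$$
If $\Delta=0$, then $e^{\xi^TV\xi/2}\chi_\tau(\xi)$ is constant, so $\tau=\gamma_V\otimes\tau_M$.

A $2n$-tuple $X$ of operators has matrix entries $X_{jl}\in\mathbb C^{2n}$. Define
$$\mathcal N_{\tau,V}(X)=\sum_{j,l}X_{jl}^*\,T(p_j,p_l)X_{jl},\qquad T(p,q)=\int_0^1\big(tpV^-+(1-t)qV^+\big)^{-1}dt .$$
Each $T(p,q)$ is positive definite, and $T(1,1)=G(V)$. Choose an invertible matrix $Z$ with $V^-=Z\operatorname{diag}(u_\alpha)Z^*$ and $V^+=Z\operatorname{diag}(v_\alpha)Z^*$. Then
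$$T(p,q)=(Z^*)^{-1}\operatorname{diag}\big(1/L(pu_\alpha,qv_\alpha)\big)Z^{-1}. \tag{12}$$

**Lemma 4.** Under these assumptions,
$$\mathcal N_{\tau,V}(\Delta)=\sum_a\langle\Delta_a,d_a\rangle_\tau-\operatorname{tr}G(V)\big(V-V(\tau)\big)<\infty .$$

*Proof.* Write $p=p_j$ and $q=p_l$. From $d_{jl}=i(q-p)K_{jl}$ and $e_{jl}=\frac12(p+q)\Omega K_{jl}$ we get
$$\Delta_{jl}=-i(pV^--qV^+)K_{jl}.$$
By (12),
$$T(p,q)(pV^--qV^+)=\log(p/q)\,I+T(1,1)(V^--V^+)=\log(p/q)\,I-iG(V)\Omega .$$
Hence
$$T(p,q)\Delta_{jl}=\frac{d_{jl}}{L(p,q)}-G(V)R_{jl}.$$
Multiply by $\Delta_{jl}^*$ and sum over $j,l$. Both sums on the right converge absolutely, and (10) evaluates the second. ∎

## 4. Proof of Theorem C

**Step 0: existence.** The function
$$\sum_kc_ks(V_k')+\sum_i\big[-\lambda_is(V_i)+\tfrac12\operatorname{tr}H_iV_i\big] \tag{13}$$
is continuous and coercive on covariance matrices, so it has a minimizer. All $V_k'$ are strict, because the channels are noisy.

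Suppose some $V_i$ in a minimizer were not strict. Replacing it by $(1+t)V_i$ would raise $s(V_i)$ by at least a constant times $t\log(1/t)$, while the other terms change by $O(t)$. This is impossible. So every minimizer of (13) is strict, and by (F3) it solves (4).

The functional $F$ is invariant under displacements. Replace each $\operatorname{tr}H_iV(\rho_i)$ by $\operatorname{Tr}\rho_iR^TH_iR$. The new functional dominates $F$ and agrees with it on centered states. By (F1) and lower semicontinuity of the energy, it attains its minimum. Centering a minimizer gives a minimizer of $F$.

Fix **any** strict solution $(V_i)$ of (4) and **any** centered minimizer $(\rho_i)$ of $F$. We will show that $\rho_i=\gamma_{V_i}\otimes\mu_i$. This also proves that the solution of (4) is unique.

Put
$$\omega_k=\Lambda_k\big(\textstyle\bigotimes_i\rho_i\big),\qquad\Lambda_{ki}(X)=\Lambda_k(\rho_1\otimes\dots\otimes X\otimes\dots\otimes\rho_m),$$
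with $X$ in slot $i$. The channel $\Lambda_{ki}$ maps $(\rho_i)_x$ to $(\omega_k)_{B_{ki}x}$. Each $\omega_k$ is centered. Lemma 3(b) applies to it, because $(B_k,Y_k-\varepsilon I)$ is a channel for small $\varepsilon$.

**Step 1: each $\rho_i$ is regular.** Write $\rho=\rho_i$. If it is not regular, there are a vector $x$ and a unit vector $\psi\in\ker\rho$ with $w=\langle\psi|\rho_x|\psi\rangle>0$.

Let $\rho^t=(1-t)\rho+t\rho_x$. Compressing to $\psi$ gives
$$S(\rho^t)-S(\rho)\ge tD(\rho_x\|\rho^t)\ge tw\big(\log(1/t)-1\big).$$
The $k$th output entropy increases by at most $tD((\omega_k)_{B_{ki}x}\|\omega_k)=O(t)$. The remaining terms of $F$ also change by $O(t)$. For small $t$ this contradicts minimality.

**Step 2: the Hessian is nonnegative.** Let $\mathcal D_i$ be the space of traceless trace-class operators $X$ on the support of $\rho_i$ with $\|X\|_{\rho_i}<\infty$. We claim that on $\mathcal D_i$,
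$$Q_i(X):=\lambda_i\|X\|_{\rho_i}^2-\sum_kc_k\|\Lambda_{ki}X\|_{\omega_k}^2-\mathsf r(X)^*H_i\,\mathsf r(X)\ge0. \tag{14}$$

Write $X^\circ=X-(\operatorname{Tr}X)\rho_i$. If $X$ is a finite Hermitian matrix, replace $\rho_i$ by $\rho_i\pm tX^\circ$ and add the two inequalities expressing minimality. The quadratic term of the covariance is $-t^2\mathsf r(X^\circ)\mathsf r(X^\circ)^T$. So Lemma 2(b) gives $Q_i(X^\circ)\ge0$. Every term of (14) splits over Hermitian and anti-Hermitian parts, so the same holds for every finite matrix.

For $X\in\mathcal D_i$, the operators $(\Pi X\Pi)^\circ$ converge to $X$ both in trace norm and in $\|\cdot\|_{\rho_i}$. Their images under $\Lambda_{ki}$ converge in trace norm, hence entrywise. Fatou's lemma gives (14).

**Step 3: displacements are null vectors.** Let $d^i$ and $d'^k$ be the tuples $d$ of $\rho_i$ and $\omega_k$. By (1) and (8),
$$\Lambda_{ki}d_a^i=\sum_b(B_{ki})_{ba}\,d'^k_b. \tag{15}$$
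Replace $\rho_i$ by the equal mixture of its displacements by $\pm\theta$ along the $a$th axis. The covariance term of $F$ increases by $\frac12\theta^2(H_i)_{aa}$, and the $J_i$ term is unchanged. Minimality, Lemma 3(a) at the input and Lemma 3(b) at the outputs give
$$\lambda_i\|d_a^i\|^2_{\rho_i}\le\sum_kc_k\|\Lambda_{ki}d_a^i\|^2_{\omega_k}+(H_i)_{aa}<\infty.$$
Thus $d_a^i\in\mathcal D_i$, and $Q_i(d_a^i)\le0$ by (10). Since $Q_i$ is nonnegative, the Cauchy–Schwarz inequality for its sesquilinear form gives
$$Q_i(X,d_a^i)=0\qquad\text{for all }X\in\mathcal D_i. \tag{16}$$

**Step 4: the total defect is conserved.** Let $\Delta^i,\mathcal N_i$ be the Stein defect and quadratic form of $(\rho_i,V_i)$. Let $\Delta'^k,\mathcal N_k'$ be those of $(\omega_k,V_k')$. We have
$$\chi_{\omega_k}(\xi)=e^{-\xi^TY_k\xi/2}\,\Psi_k\big(\textstyle\bigotimes_i\chi_{\rho_i}(B_{ki}^T\xi)\big).$$
Apply $i(V_k'\xi+\nabla)$ and use (11). The $Y_k$ terms cancel, leaving
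$$\Delta'^k_b=\sum_{i,a}(B_{ki})_{ba}\,\Lambda_{ki}\Delta_a^i. \tag{17}$$

Put $X=\Delta_a^i\in\mathcal D_i$ in (16) and sum over $i$ and $a$. By (10), (15) and (17),
$$\sum_{i,a}\lambda_i\langle\Delta_a^i,d_a^i\rangle_{\rho_i}-\sum_{k,b}c_k\langle\Delta'^k_b,d'^k_b\rangle_{\omega_k}=\sum_i\operatorname{tr}H_i\big(V_i-V(\rho_i)\big).$$
Insert (4) on the right, and note that
$$V_k'-V(\omega_k)=\sum_iB_{ki}\big(V_i-V(\rho_i)\big)B_{ki}^T .$$
Lemma 4 then turns the identity into
$$\sum_i\lambda_i\mathcal N_i(\Delta^i)=\sum_kc_k\mathcal N_k'(\Delta'^k)<\infty. \tag{18}$$

**Step 5: the total defect is strictly contracted.** Put $\Lambda^\circ_{ki}X=\Lambda_{ki}X^\circ$. In each of the three norms, $\|X^\circ\|^2=\|X\|^2-|\operatorname{Tr}X|^2$. For finite matrices $X_i$ we have
$$\sum_kc_k\|\Lambda_{ki}^\circ X_i\|^2_{\omega_k}\le\lambda_i\|X_i\|^2_{\rho_i}\quad\text{for each }i, \tag{19}$$
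$$\Big\|\sum_i\Lambda_{ki}^\circ X_i\Big\|^2_{\omega_k,\bullet}\le\sum_i\|X_i\|^2_{\rho_i,\bullet}\quad\text{for each }k\text{ and }\bullet\in\{<,>\}. \tag{20}$$
The first inequality follows from (14). The second follows from Lemma 2(a), because the operators $\rho_1\otimes\dots\otimes X_i^\circ\otimes\dots\otimes\rho_m$ are mutually orthogonal for the $\bullet$-norm of $\bigotimes_i\rho_i$.

There is also a $\kappa\in(0,1)$ such that
$$\sum_kc_kB_{ki}^TG(V_k')B_{ki}\le\kappa\lambda_iG(V_i)\quad\text{for each }i, \tag{21}$$
$$B_k^T(V_k'^\pm)^{-1}B_k\le\kappa\bigoplus_i(V_i^\pm)^{-1}\quad\text{for each }k. \tag{22}$$
Here (21) follows from (4) and $H_i>0$. For (22), noisiness gives $B_k(\bigoplus_iV_i^\pm)B_k^T\le\kappa V_k'^\pm$ when $\kappa$ is close to $1$. This is equivalent to (22), since a matrix and its adjoint have the same norm.

For tuples $X^i$ of finite matrices, define
$$(\mathcal EX)^k=\sum_i(\Lambda^\circ_{ki}\otimes B_{ki})X^i .$$
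An inequality between Hilbert norms survives tensoring with the identity on another Hilbert space. So (20), followed by (21), gives
$$\sum_kc_k\|(\mathcal EX)^k\|^2_{(\omega_k,\bullet)\otimes G(V_k')}\le\sum_{k,i}c_k\|(1\otimes B_{ki})X^i\|^2_{(\rho_i,\bullet)\otimes G(V_k')}\le\kappa\sum_i\lambda_i\|X^i\|^2_{(\rho_i,\bullet)\otimes G(V_i)}.$$
Similarly (22), followed by (19), gives
$$\sum_kc_k\|(\mathcal EX)^k\|^2_{\omega_k\otimes(V_k'^\pm)^{-1}}\le\kappa\sum_{k,i}c_k\|(\Lambda_{ki}^\circ\otimes1)X^i\|^2_{\omega_k\otimes(V_i^\pm)^{-1}}\le\kappa\sum_i\lambda_i\|X^i\|^2_{\rho_i\otimes(V_i^\pm)^{-1}}.$$

On each input and output, use the coordinates $(Z^{-1}X_{jl})_\alpha$ from (12), multiplied by $\sqrt{\lambda_i}$ or $\sqrt{c_k}$ respectively. Attach $(p,q,u,v)=(p_j,p_l,u_\alpha,v_\alpha)$ to such a coordinate. The four inequalities just proved say that
$$pL(u,v),\quad qL(u,v),\quad uL(p,q),\quad vL(p,q)$$
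are admissible for every finite submatrix of $\kappa^{-1/2}\mathcal E$. By Lemma 1, so is $L(pu,qv)$. Exhausting the output coordinates and using (12), we obtain
$$\sum_kc_k\mathcal N_k'\big((\mathcal EX)^k\big)\le\kappa\sum_i\lambda_i\mathcal N_i(X^i).$$

Take $X^i=\Pi\Delta^i\Pi$ and let the projections increase. By (17), $(\mathcal EX)^k\to\Delta'^k$ in trace norm. Fatou's lemma gives
$$\sum_kc_k\mathcal N_k'(\Delta'^k)\le\kappa\sum_i\lambda_i\mathcal N_i(\Delta^i).$$
Together with (18) and $\kappa<1$, this forces every $\Delta^i$ to vanish. By (11), $\rho_i=\gamma_{V_i}\otimes\mu_i$. ∎

## 5. Proofs of Theorems A and B

Fix finitely many noisy Gaussian channels on $A_1\cdots A_m$. For a tuple $\mathbf V=(V_i)$ of covariance matrices, let
$$f(\mathbf V)=\big((s(V_k'))_k,\ (-s(V_i))_i,\ (\tfrac12V_i)_i\big).$$
Order such vectors componentwise, using the semidefinite order on the matrix components.

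Let $\mathcal C$ be the open cone of all $y=((c_k),(\lambda_i),(H_i))$ with positive numbers $c_k,\lambda_i$ and positive definite $H_i$. Then $\langle y,f(\mathbf V)\rangle$ is the function (13). Denote its minimum by $\psi(y)$. By Step 0 and Theorem C, the minimizer $\mathbf V(y)$ is unique.

**Lemma 5.** If $\langle y,z\rangle\ge\psi(y)$ for all $y\in\mathcal C$, then $f(\mathbf V)\le z$ for some $\mathbf V$. If a group of permutations of the inputs permutes the channels and fixes $z$, then $\mathbf V$ can be chosen invariant under that group.

*Proof.* The function $\psi$ is concave. The minimizer $\mathbf V(y)$ is unique and locally bounded, hence continuous in $y$. The inequalities
$$\langle y'-y,f(\mathbf V(y'))\rangle\le\psi(y')-\psi(y)\le\langle y'-y,f(\mathbf V(y))\rangle$$
show that $\psi$ is differentiable, with $\nabla\psi(y)=f(\mathbf V(y))$.

The function
$$b(y)=\sum_k(\log c_k-c_k)+\sum_i\big(\log\lambda_i-\lambda_i+\log\det H_i-\operatorname{tr}H_i\big)$$
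is strictly concave and has compact superlevel sets in $\mathcal C$. Since $\psi(y)-\langle y,z\rangle\le0$, the function $\psi(y)-\langle y,z\rangle+\varepsilon b(y)$ has a unique maximizer $y_\varepsilon\in\mathcal C$ for each $\varepsilon>0$. At that point,
$$f(\mathbf V(y_\varepsilon))=z-\varepsilon\nabla b(y_\varepsilon)\le z+\varepsilon\mathbf 1,$$
where $\mathbf 1$ has components $1$ and $I$. In particular, $\mathbf V(y_\varepsilon)$ stays bounded as $\varepsilon\to0$, and any limit point works. In the symmetric case, uniqueness makes $y_\varepsilon$ and $\mathbf V(y_\varepsilon)$ invariant. ∎

**Proof of Theorem A.** For each state $\rho$, let $\mathcal K_\rho$ be the set of covariance matrices $V\le V(\rho)$ with $s(V)\ge S(\rho)$. It is compact, and nonempty by (F3). We seek a point of $\prod_\rho\mathcal K_\rho$ satisfying (2) for all tuples and all noisy $\Phi$. Each instance of (2) is a closed condition. By Tychonoff's theorem it suffices to satisfy finitely many instances.

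These instances involve finitely many distinct states. Each state occurs at most $N$ times in any one tuple, for some $N$. Create $N$ input slots for each state. Regard each given channel as a channel on all slots that discards the unused ones; it is still noisy. Enlarge the family of channels so that it is invariant under permutations of slots carrying the same state.

With $\rho_i$ the state in slot $i$, put
$$z=\Big(\big(S(\Phi_k(\textstyle\bigotimes_i\rho_i))\big)_k,\ (-S(\rho_i))_i,\ (\tfrac12V(\rho_i))_i\Big).$$
Theorem C, with all $M_i$ trivial and $J_i=0$, gives $\langle y,z\rangle\ge\psi(y)$. Lemma 5 now gives covariance matrices satisfying all the required inequalities. By invariance, slots carrying the same state receive the same matrix.

We have thus obtained $\flat$ with $V(\rho^\flat)\le V(\rho)$, $S(\rho^\flat)\ge S(\rho)$, and (2) for noisy channels. By (F1), inequality (2) extends to all Gaussian channels. The identity channel then gives $S(\rho^\flat)=S(\rho)$. ∎

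**Proof of Theorem B.** Consider the pairs $(V,\nu)$ with $V\le\bar V$, barycenter $\bar\nu=\bar\rho_M$, and
$$Ns(V)+\int S\,d\nu\ge\int S\,d\pi. \tag{23}$$
They form a compact set, with the weak topology on measures. Each instance of (3) is a closed condition.

It suffices to satisfy (3) for finitely many pairs $(\Phi_k,\Psi_k)$ with $\Phi_k$ noisy. Compactness then gives all such pairs, and (F1) with dominated convergence removes the noise. Equality for the identity channels follows from (23).

Let $\psi$ be defined by the channels $\Phi_k$ on a single copy of $A$, and let $y=(c,\lambda,H)$. Apply Theorem C to the single input $A^{\otimes N}M$, the channels $\Lambda_k=\Phi_k^{\otimes N}\otimes\Psi_k$, and the matrix $H^{\oplus N}$. The solution of (4) is $V(y)^{\oplus N}$. Hence for every $\rho$ and every Hermitian $J$,
$$F(\rho)\ge N\psi(y)+\min_\mu\Big[\sum_kc_kS(\Psi_k\mu)-\lambda S(\mu)+\operatorname{Tr}J\mu\Big]. \tag{24}$$

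For an arbitrary probability measure $\nu$ on the states of $M$, define
$$z(\nu)=\Big(\tfrac1N\Big[\int S(\Lambda_k\rho)\,d\pi-\int S(\Psi_k\mu)\,d\nu\Big]_k,\ \ \tfrac1N\Big[\int S\,d\nu-\int S\,d\pi\Big],\ \ \tfrac12\bar V\Big).$$
Integrate (24) against $\pi$ and use $\int V(\rho)\,d\pi\le V(\bar\rho)$. This shows that for each $(y,J)$, some point mass $\nu$ satisfies
$$\psi(y)-\langle y,z(\nu)\rangle+\tfrac1N\operatorname{Tr}J(\bar\nu-\bar\rho_M)\le0 .$$

The left side is concave and continuous in $(y,J)$. It is affine and continuous in $\nu$, which ranges over a compact convex set. By Sion's minimax theorem, a single $\nu$ satisfies the inequality for all $(y,J)$.

Since $J$ is arbitrary, $\bar\nu=\bar\rho_M$. Lemma 5, applied to $z(\nu)$, gives $V\le\bar V$ satisfying (23) and the required instances of (3). ∎

## 6. Consequences

### Constrained output entropies and Brascamp–Lieb inequalities

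A *quadratic constraint* is a bound $\operatorname{Tr}\rho\,R^THR\le E$ with $H$ real and positive semidefinite.

**Corollary 1.** Let $\Phi_k$ be Gaussian channels, let $c_k\ge0$, and let $\lambda_i\in\mathbb R$. The best constant $C$ in
$$\sum_i\lambda_iS(\rho_i)\le\sum_kc_kS\big(\Phi_k(\rho_1\otimes\dots\otimes\rho_m)\big)+C$$
is determined by Gaussian states. This remains true under any family of quadratic constraints on the individual inputs, and with any of the input entropies prescribed.

*Proof.* Replacing each $\rho_i$ by $\rho_i^\flat$ preserves the constraints and the left side, and does not increase the right side. ∎

When all $\lambda_i=0$ and no entropy is prescribed, pure Gaussian states suffice. Indeed, every covariance matrix dominates a pure one, and $s$ is increasing. So for Gaussian channels, the pure-state reduction of [1] holds for any number of quadratic constraints and any number of outputs.

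### A multiport entropy photon-number inequality

Call $(B,Y)$ *phase-insensitive* if $O_\theta'B=BO_\theta$ and $O_\theta'YO_\theta'^T=Y$ for all $\theta$. Here $O_\theta$ and $O'_\theta$ rotate every input and output mode by $\pm\theta$, with a fixed sign for each mode. This includes all passive interferometers and two-mode squeezers, with any set of outputs discarded.

**Corollary 2.** Let $\Phi$ be a phase-insensitive channel with $m$ input modes and any number of output modes. Let $\rho_1,\dots,\rho_m$ be $N$-mode states, and let $\tau_i$ be the one-mode thermal state with entropy $S(\rho_i)/N$. Then
$$S\big(\Phi^{\otimes N}(\rho_1\otimes\dots\otimes\rho_m)\big)\ge N\,S\big(\Phi(\tau_1\otimes\dots\otimes\tau_m)\big),$$
where the $j$th copy of $\Phi$ acts on the $j$th mode of each input.

*Proof.* By (F1), we may assume that $\Phi$ is noisy and all $S(\rho_i)>0$. Put $V_i=V(\tau_i)$, and let $V'$ be the corresponding output covariance.

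The symmetric $2\times2$ matrix $B_i^TG(V')B_i$ is rotation invariant. So it equals $\lambda_i^0G(V_i)$ for some $\lambda_i^0\ge0$. Hence the matrices $V_i^{\oplus N}$ solve (4) for $\Phi^{\otimes N}$ with
$$c=1,\qquad\lambda_i=\lambda_i^0+\varepsilon,\qquad H_i=\varepsilon G(V_i)^{\oplus N}.$$
By Theorem C, $F((\rho_i))\ge F((\tau_i^{\otimes N}))$. The input entropies cancel. Let $\varepsilon\to0$. ∎

This is a quantum counterpart of the Zamir–Feder inequality [23]. The beam splitter case is the theorem of [6]. A two-mode squeezer gives the amplifier version.

### Entropic uncertainty relations

Let $h_\rho(X)$ be the differential entropy of the outcome of measuring $X$ in the state $\rho$.

**Corollary 3.** For every tuple $X$ of linearly independent commuting quadratures,
$$h_{\rho^\flat}(X)\le h_\rho(X).$$
In particular, for one mode, $X_\theta=Q\cos\theta+P\sin\theta$ and $N\ge2$,
$$\sum_{k=0}^{N-1}h_\rho(X_{\pi k/N})\ge\frac N2\log(\pi e), \tag{25}$$
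with equality for the vacuum.

For even $N$, inequality (25) follows from the usual position–momentum relation. For odd $N$ it is the regular-polygon inequality conjectured by Kechrimparis and Weigert [24].

*Proof.* Let $X$ have $d$ components, and let $Z,Z',Z''$ be independent standard normal vectors in $\mathbb R^d$. Measure $X$, then prepare the $d$-mode coherent state centered at $W=t(X,Z')$. This is a Gaussian channel.

By the Berezin–Lieb inequalities [20], its output entropy $S$ satisfies
$$h(W)\le S+d\log2\pi\le h\big(W+(Z,Z'')\big).$$
Use the lower bound for $\rho^\flat$ and the upper bound for $\rho$. Theorem A gives
$$h_{\rho^\flat}(X)\le h_\rho(X+Z/t)+\tfrac d2\log(1+t^{-2}).$$
Differential entropy is upper semicontinuous under weak convergence with convergent second moments. Letting $t\to\infty$ proves the first claim.

It remains to check (25) for pure Gaussian states. For these,
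$$\operatorname{Var}X_\theta=\tfrac12\big|\cosh r+e^{i(2\theta+\alpha)}\sinh r\big|^2$$
for some $r\ge0$ and $\alpha$. The product of the $N$ variances is at least $2^{-N}(\cosh^Nr-\sinh^Nr)^2\ge2^{-N}$. This gives (25). ∎

### Additivity with arbitrary partners

Give each copy of $A$ the Hamiltonian $\frac12R^THR$ with $H>0$, and let $E$ be at least its ground state energy. For a channel $\Lambda$ with complementary channel $\Lambda^c$, put
$$C_1(\Lambda;E,P)=\sup_\pi\Big\{S(\Lambda\bar\rho)+\int\big[S(\rho)-S(\Lambda^c\rho)\big]d\pi\Big\}.$$
The supremum is over ensembles with mean bosonic energy at most $E$ and $\int S\,d\pi\le P$. We omit $E$ for finite-dimensional channels.

This is Shor's one-shot expression for classical communication assisted by $P$ nats of entanglement [25]. At $P=0$ it is the Holevo capacity.

Every Gaussian channel $\Phi$ has a Gaussian complement $\Phi^c$ [21]. Define
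$$C_G(E,P)=\max\big\{S(\Phi\gamma_{\bar V})+s(V)-S(\Phi^c\gamma_V):\ V\le\bar V,\ s(V)\le P,\ \tfrac12\operatorname{tr}H\bar V\le E\big\},$$
where $V$ and $\bar V$ range over covariance matrices.

**Corollary 4.** For every Gaussian channel $\Phi$, every finite-dimensional channel $\Psi$ and every $N$,
$$C_1(\Phi^{\otimes N}\otimes\Psi;NE,P)=\sup_{\substack{P_1,P_2\ge0\\NP_1+P_2=P}}\big[N\,C_G(E,P_1)+C_1(\Psi;P_2)\big].$$

*Proof.* For "$\ge$", use independent normal displacements of $\gamma_V$ with covariance $\bar V-V$, together with any ensemble for $\Psi$.

For "$\le$", take an admissible ensemble $\pi$ and apply Theorem B. The energy bound gives $\frac12\operatorname{tr}H\bar V\le E$. Subadditivity and (F3) give
$$S\big((\Phi^{\otimes N}\otimes\Psi)\bar\rho\big)\le NS(\Phi\gamma_{\bar V})+S(\Psi\bar\rho_M).$$
Apply (3) to $(\Phi^c,\Psi^c)$, and use the equality $Ns(V)+\int S\,d\nu=\int S\,d\pi\le P$. This gives the bound with $P_1=s(V)$. ∎

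With $\Psi$ trivial, Shor's formula needs no regularization for any Gaussian channel, and Gaussian ensembles are optimal at every $P$. The case $P=0$ of that statement is the capacity theorem of [7].

Taking $P=0$, replacing $\Psi$ by $\Psi^{\otimes N}$ and regularizing, we obtain for the classical capacity
$$C(\Phi\otimes\Psi;E)=C(\Phi;E)+C(\Psi).$$
Theorem B with $\pi$ a point mass likewise shows that the minimal output entropy of $\Phi\otimes\Psi$ is additive. This holds under any quadratic constraints on the bosonic input.

Finally, let $E_F$ be the entanglement of formation, defined using Borel ensembles of pure states.

**Corollary 5.** Let a bosonic system $A$ and a finite-dimensional system $M$ each be split between two parties. Every state $\rho$ on $AM$ satisfies
$$E_F(\rho)\ge E_F(\gamma_{V(\rho)})+E_F(\rho_M).$$
In particular, $E_F(\gamma\otimes\mu)=E_F(\gamma)+E_F(\mu)$ for every Gaussian state $\gamma$ and every finite-dimensional state $\mu$.

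*Proof.* Apply Theorem B with $N=1$ to a pure-state ensemble for $\rho$. The equality case shows that $\gamma_V$ and $\nu$-almost every $\mu$ are pure. Since $V\le V(\rho)$, the state $\gamma_{V(\rho)}$ is a mixture of displacements of $\gamma_V$, and displacements are local unitaries. Apply (3) to the partial traces over one party, and take the infimum over ensembles. Product ensembles give the reverse inequality for $\gamma\otimes\mu$. ∎
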